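\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{cite}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\s}{\mathbb S}
\newcommand{\bE}{\mathbb E}
\newcommand{\bF}{\mathbb F}
\newcommand{\kH}{\mathcal H}
\newcommand{\kI}{\mathcal I}
\newcommand{\kL}{\mathcal L}
\newcommand{\kM}{\mathcal M}
\newcommand{\kN}{\mathcal N}
\newcommand{\kO}{\mathcal O}
\newcommand{\kS}{\mathcal S}
\newcommand{\kU}{\mathcal U}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\PV}{PV}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
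\numberwithin{equation}{section}

\title[The gradient flow of the Loewner energy]{The $L_2$-gradient flow of the Loewner energy for rectifiable Jordan curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $L_2$-gradient flow of the Loewner energy, a nonlocal evolution of third order for plane curves, can be started from every rectifiable Jordan curve. The solution is smooth and embedded for all positive times, and it converges exponentially to a circle. The proof combines a gradient inequality, valid for all smooth Jordan curves with a universal constant, with a quasilinear parabolic formulation in $H^{-1}(\mathbb S)$ whose phase space is the critical space $H^{1/2}(\mathbb S)$. For Weil--Petersson initial curves we also obtain continuous dependence and uniqueness among solutions of bounded energy.
\end{abstract}
\maketitle

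\section{Introduction}\label{Sec:1}

The subject of this paper is the motion of a Jordan curve $\Gamma(t)\subset\C$ by the law
\begin{subequations}\label{P}
\begin{equation}\label{P:1}
V=\tau^2(S_+-S_-)\qquad\text{on $\Gamma(t)$, $t>0$.}
\end{equation}
A given initial curve $\Gamma_0$ is to be attained in the sense that
\begin{equation}\label{P:2}
\Gamma(t)\to\Gamma_0\quad\text{in the Hausdorff distance as $t\to0$.}
\end{equation}
\end{subequations}
Here $\tau\in\C$ is the unit tangent of the positively oriented curve and $V$ is the velocity in the direction of the inner normal $i\tau$. To define $S_\pm$, let $\Omega_+$ and $\Omega_-$ be the bounded and the unbounded component of $\C\setminus\Gamma$. Let $f:\D\to\Omega_+$ and $g:\D^*\to\Omega_-$, with $g(\infty)=\infty$, be conformal maps defined on the unit disc and on its exterior. Then
\[
S_+:=\kS(f^{-1}),\qquad S_-:=\kS(g^{-1}),\qquad\text{where}\quad \kS h:=\frac{h'''}{h'}-\frac32\Big(\frac{h''}{h'}\Big)^2
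\]
is the Schwarzian derivative. The right side of \eqref{P:1} is real. It equals $-\pi/2$ times the $L_2(\Gamma)$-gradient of the Loewner energy
\begin{equation}\label{IL}
I(\Gamma):=\frac1\pi\int_\D\Big|\frac{f''}{f'}\Big|^2dA+\frac1\pi\int_{\D^*}\Big|\frac{g''}{g'}\Big|^2dA+4\log\Big|\frac{f'(0)}{g'(\infty)}\Big|.
\end{equation}
By a smooth solution to \eqref{P:1} we mean a family $\Gamma(t)=z(t,\s)$ that obeys this law, where $\s:=\R/2\pi\Z$, the map $z$ is smooth, and each $z(t,\cdot)$ is an embedding.

The functional \eqref{IL} has two origins. Takhtajan and Teo \cite{TT06} introduced it, as the universal Liouville action, and showed that it is a K\"ahler potential for the Weil--Petersson metric. Wang \cite{W19} identified it with the Dirichlet energy of the Loewner driving function \cite{RW21}, which arises in the theory of SLE, and expressed it through determinants of Laplacians. The energy is M\"obius invariant and vanishes only on circles. The curves of finite energy are called Weil--Petersson curves. They are the chord-arc curves with an arclength parametrization in $H^{3/2}$, cf. \cite{Bi25,SW21}. They need not be ${\rm C}^1$, but a single corner makes the energy infinite.

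As for gradient flows of $I$, Bridgeman, Bromberg, Vargas Pallete, and Wang \cite{BBVW} treated the flow with respect to the Weil--Petersson metric. This is an ordinary differential equation for curves modulo M\"obius maps, and it carries each curve of finite energy to the circle. The $L_2$-gradient flow has been studied for the M\"obius energy, which is finite on the same class of plane curves and has recently been compared with $I$ by Martino and Wang \cite{MW26}. He \cite{He00} proved local solvability of that flow, and Blatt \cite{Bl20} showed, by $\e$-regularity and blow-up analysis, that it deforms every smooth plane Jordan curve into a circle. For the Loewner energy the first variation is known \cite{TT06,SuW24}, but we are not aware of an earlier result on \eqref{P}, even for smooth data and short times.

The model for such statements is the curve shortening flow. It makes embedded curves round \cite{GH86,Gr87}, and Lauer \cite{La13} proved that it can be started from any rectifiable Jordan curve. These theorems depend on the maximum principle. Flows of higher order have no such principle, and many of them do not preserve embeddedness \cite{Bl10}.

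Our purpose is to show that counterparts of the theorems of Grayson and Lauer nevertheless hold for \eqref{P}. Linearized at a straight line, \eqref{P:1} reads $\p_th+2(-\p_x^2)^{3/2}h=0$. Moreover, if $\Gamma(t)$ is a solution and $\lambda>0$, then so is
\[
\Gamma_\lambda(t):=\lambda^{-1}\Gamma(\lambda^3t).
\]
Thus \eqref{P} has the order and the scaling of the Muskat problem with surface tension. The energy is critical for this scaling, whereas the length, which is all that we assume to be finite, is supercritical.

\begin{thm}\label{MT}
Let $\Gamma_0$ be a rectifiable Jordan curve of length $L_0$. Then \eqref{P} has a smooth solution $\{\Gamma(t)\}_{t\in(0,\infty)}$ with the following properties.
\begin{itemize}
\item[(i)] The length of $\Gamma(t)$ is nonincreasing and tends to $L_0$ as $t\to0$. With a universal constant $c>0$,
\begin{equation}\label{decay}
I(\Gamma(t))\leq\big(e^{ct/L_0^3}-1\big)^{-1/2}\qquad\text{for all $t>0$.}
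\end{equation}
\item[(ii)] As $t\to\infty$, suitable constant speed parametrizations of $\Gamma(t)$ converge to that of a circle of positive radius, exponentially fast in ${\rm C}^k(\s)$ for each $k\in\N$.
\end{itemize}
If $\Gamma_0$ is a Weil--Petersson curve, then in addition:
\begin{itemize}
\item[(iii)] For all $t>0$,
\[
I(\Gamma(t))+\frac2\pi\int_0^t\int_{\Gamma(t')}V^2\,ds\,dt'=I(\Gamma_0).
\]
\item[(iv)] Every smooth solution to \eqref{P} on an interval $(0,T)$ along which $I$ is bounded coincides with this one. The solution depends continuously on $\Gamma_0$ when curves are described by their length, their barycenter, and their tangent angle in the topology of $H^{1/2}(\s)$, see Theorem~\ref{T:G}.
\end{itemize}
\end{thm}

No smallness is assumed. By \eqref{decay}, the energy becomes small within a time that depends only on $L_0$. We do not prove uniqueness for initial curves of infinite energy.

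The proof needs no blow-up analysis. Its starting point is that $S_+$ and $S_-$ are the Cauchy integral of their jump, hence of the velocity, while $\im(\tau^2S_\pm)$ is minus the derivative of the curvature. The dissipation therefore controls the critical norm in which we solve the equation locally. The same representation leads to the gradient inequality behind \eqref{decay}.

For the local theory we use the tangent angle and the length as unknowns, as in \cite{HLS94}. We realize the equation as a quasilinear parabolic problem in a Sobolev space of negative order, with singular integral operators that depend smoothly on the curve. This technique is used in \cite{MM21} for the Muskat problem in subcritical spaces. To work at the critical regularity we argue by maximal regularity, in the manner of \cite{CL94}.

\subsection*{Notation}
Given a Jordan curve $\Gamma$, we write $L(\Gamma)$ for its length, $s$ for arclength, and $\kappa$ for the curvature, so that $\p_s\tau=i\kappa\tau$. The function equal to $S_\pm$ in $\Omega_\pm$ is denoted by $S$, and for smooth curves we set
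\[
G:=G_\Gamma:=\tau^2(S_+-S_-).
\]
The reciprocal $\varrho$ of the hyperbolic density on $\C\setminus\Gamma$ is given by
\[
\varrho(\phi(\zeta)):=\tfrac12\big|1-|\zeta|^2\big|\,|\phi'(\zeta)|,\qquad\phi\in\{f,g\}.
\]
A rectifiable Jordan curve is $K$-chord-arc if any two of its points are joined by a subarc whose length is at most $K$ times their distance. It is asymptotically smooth if this ratio tends uniformly to $1$ as the distance tends to $0$. We write $\kH^p$ for the Hardy spaces of $\D$, normed by $L_p(\T,|d\zeta|)$ with $\T:=\p\D$. A function $F$ on $\D^*$ is said to lie in $\kH^p$ if $F(1/\zeta)$ does.

The spaces $H^k:=H^k(\s)$ and $L_2:=H^0$ consist of real-valued elements. We let $\|\cdot\|_q$ be the norm of $L_q(\s)$, $\langle\varphi\rangle$ the mean of $\varphi$, and $\p^{-1}\varphi$ the primitive of $\varphi-\langle\varphi\rangle$ with mean zero. The Hilbert transform is
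\[
H\varphi(x):=-\frac1{2\pi}\PV\int_{-\pi}^\pi\varphi(x+y)\cot(y/2)\,dy,
\]
and $\Lambda:=H\p_x$ is the Fourier multiplier with symbol $|n|$.

We use the following known results.
\begin{itemize}
\item[(a)] If $\Gamma$ is smooth, then $f$ and $g$ are diffeomorphisms up to the boundary. Once normalized, they depend continuously on $\Gamma$ in the ${\rm C}^\infty$-topology, and smoothly on the parameter of a smooth family of curves. The area and distortion theorems, the Kraus--Nehari bound, and the Schwarz lemma give $|f'(0)|\leq|g'(\infty)|$ and
\begin{equation}\label{dist}
(1-|\zeta|^2)\Big|\frac{f''}{f'}\Big|\leq6,\qquad(|\zeta|^2-1)\Big|\frac{\zeta g''}{g'}\Big|\leq6,\qquad\varrho^2|S|\leq\frac32,\qquad2\varrho\geq\dist(\cdot,\Gamma).
\end{equation}
We refer to \cite{Du70,GM05,Po75,Po92} for classical function theory.
\item[(b)] The energy is nonnegative and M\"obius invariant. For a Jordan curve through $\infty$ it equals $\pi^{-1}$ times the sum of the Dirichlet integrals of $\log|\phi_\pm'|$, where $\phi_\pm$ map the two half-planes conformally onto the two sides of the curve and fix $\infty$, cf. \cite[Theorems 1.1 and 1.4]{W19}. A curve with $I(\Gamma)\leq E$ is a quasicircle with a constant that depends only on $E$, cf. \cite[Proposition 2.9]{RW21}.
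\item[(c)] If $\Gamma$ is rectifiable and $0<\lambda<1$, then $L(f(\lambda\T))\leq L(\Gamma)$. Moreover, $I(f(\lambda\T))\leq I(\Gamma)$, cf. \cite[Corollary 1.5]{VW20}.
\item[(d)] If $\Gamma$ is $K$-chord-arc, the Cauchy integral $F$ of a complex density $\omega\in L_2(\Gamma)$ satisfies $(F\circ\phi)(\phi')^{1/2}\in\kH^2$ for $\phi\in\{f,g\}$. Its nontangential limits $F_\pm$ obey the Plemelj formulas almost everywhere, and $\|F_\pm\|_{L_2(\Gamma)}\leq C(K)\|\omega\|_{L_2(\Gamma)}$, cf. \cite{Da84}.
\item[(e)] If $\Gamma$ is asymptotically smooth, then $\log f'\in{\rm VMOA}$, cf. \cite{Po78}. Hence $f'\in\kH^p$ for all $p<\infty$. By an inversion, the same is true of $g'$.
\end{itemize}

Two further estimates are needed. First, for each $E>0$ there is a constant $K(E)$ such that
\begin{equation}\label{CA}
\text{every smooth Jordan curve with $I(\Gamma)\leq E$ is $K(E)$-chord-arc.}
\end{equation}
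This is a consequence of the results in \cite{MW26}, and we derive it from (b) in Appendix~\ref{Sec:B}. Second, if $F\in\kH^1$ and $\beta(F):=\sup_{\D}(1-|\zeta|)|F(\zeta)|$, then
\begin{equation}\label{HL}
\beta(F)\leq\|F\|_{\kH^1}\qquad\text{and}\qquad\int_\D|F|^2\,dA\leq C\beta(F)\|F\|_{\kH^1}.
\end{equation}
The first bound follows from Cauchy's formula. For the second we use a pointwise argument of Hedberg type. With $F^*$ the radial maximal function, the integral of $|F|^2$ over a radius is at most $\int_0^\infty\min\{F^*,\beta(F)/y\}^2\,dy=2\beta(F)F^*$, and the Hardy--Littlewood theorem gives $\|F^*\|_{L_1(\T)}\leq C\|F\|_{\kH^1}$.

\subsection*{Outline}
Section~\ref{Sec:2} contains the gradient inequality and the a priori estimates that follow from it. In Section~\ref{Sec:3} we express the velocity through operators that depend smoothly on the tangent angle in $H^{1/2}$. In Section~\ref{Sec:4} we solve the resulting quasilinear problem, first locally and then globally, and prove Theorem~\ref{MT}. Some computations and the proof of \eqref{CA} are deferred to Appendices~\ref{Sec:A} and~\ref{Sec:B}.

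\section{Some estimates for smooth Jordan curves}\label{Sec:2}

The main goal of this section is Theorem~\ref{T:GI}, which bounds the energy in terms of its gradient and the length. We begin with four identities. The variation formula \eqref{var} is the boundary form of a result in \cite{TT06}, see also \cite{SuW24}.

\begin{lemma}\label{L:ID}
Let $\Gamma$ be a smooth Jordan curve. There are real functions $P_\pm$ such that
\begin{equation}\label{PK}
\tau^2S_\pm=P_\pm-i\p_s\kappa\qquad\text{on $\Gamma$.}
\end{equation}
In particular $G=P_+-P_-$ is real. Furthermore,
\begin{equation}\label{LA}
\int_\Gamma P_\pm\,ds=-2\int_{\Omega_\pm}\varrho|S|^2\,dA,\qquad\int_\Gamma\kappa G\,ds=2\int_{\C\setminus\Gamma}\varrho^2|S'|^2\,dA.
\end{equation}
For any smooth family of Jordan curves with normal velocity $V$,
\begin{equation}\label{var}
\frac d{dt}I(\Gamma(t))=-\frac2\pi\int_{\Gamma(t)}VG\,ds.
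\end{equation}
\end{lemma}
\begin{proof}
The computations are carried out in Appendix~\ref{Sec:A}.
\end{proof}

The next lemma provides an elliptic estimate which is linear in $G$ at every energy level.

\begin{lemma}\label{L:CR}
For every smooth Jordan curve we have
\begin{equation}\label{CR}
S(z)=\frac1{2\pi i}\int_\Gamma\frac{(\ov\tau G)(w)}{w-z}\,ds(w),\qquad\int_\Gamma\ov\tau G\,ds=\int_\Gamma w\,(\ov\tau G)(w)\,ds(w)=0.
\end{equation}
If $I(\Gamma)\leq E$, then
\begin{equation}\label{ELL}
\|\p_s\kappa\|_{L_2(\Gamma)}\leq\|S_\pm\|_{L_2(\Gamma)}\leq C(E)\|G\|_{L_2(\Gamma)}.
\end{equation}
\end{lemma}
\begin{proof}
The function $S$ is holomorphic off $\Gamma$ and has the jump $\ov\tau^2G$. The Laurent expansion of $g^{-1}$ shows that $S(z)=O(|z|^{-4})$ at infinity. Cauchy's formula gives the representation of $S$, and its expansion at infinity gives the two moment conditions. The estimate \eqref{ELL} follows from \eqref{PK}, \eqref{CA}, and (d).
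\end{proof}

\begin{thm}\label{T:GI}
There is a universal constant $C$ such that every smooth Jordan curve satisfies
\begin{equation}\label{GI}
I(\Gamma)+I(\Gamma)^3\leq CL(\Gamma)^3\int_\Gamma G^2\,ds.
\end{equation}
\end{thm}
\begin{proof}
Both sides are invariant under dilations, so we may assume that $L(\Gamma)=1$. We set
\[
I:=I(\Gamma),\qquad D:=\int_\Gamma G^2\,ds,\qquad J:=\int_{\C\setminus\Gamma}\varrho|S|^2\,dA.
\]
All constants in this proof are universal.\medskip

\noindent{\em Step 1: $I\leq C\min\{J,J^{1/2}\}$.}
We choose $f$ such that $\varrho|_{\Omega_+}$ is maximal at $f(0)$. Then $f''(0)=0$. For $\phi\in\{f,g\}$ let
\[
\psi:=(\phi')^{-1/2}=\sum_{n\in\Z}\psi_n\zeta^n.
\]
In both cases $\psi_1=0$, and $\psi''=-\psi\,\kS\phi/2$. On $\T$ we have $\tau\circ\phi=i\zeta\phi'/|\phi'|$, so the chain rule for $\kS$ yields
\begin{equation}\label{pull}
\zeta^2\kS\phi=|\phi'|^2(\tau^2S_\pm)\circ\phi.
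\end{equation}
Together with \eqref{LA} this gives
\[
2J\geq-\int_\Gamma P_\pm\,ds=2\re\int_\T\ov\psi\,\zeta^2\psi''\,|d\zeta|=4\pi\sum_nn(n-1)|\psi_n|^2\geq\int_\T|\psi'|^2\,|d\zeta|,
\]
because $2n(n-1)\geq n^2$ for $n\neq1$. Since $\phi''/\phi'=-2\psi'/\psi$ and $\int_\T|\psi|^{-2}|d\zeta|=1$, the functions
\[
F_+:=\frac{f''}{f'}\qquad\text{and}\qquad F_-(\zeta):=\frac1{\zeta^2}\frac{g''}{g'}\Big(\frac1\zeta\Big)
\]
satisfy $\|F_\pm\|_{\kH^1}\leq(8J)^{1/2}$. By (a) we also have $\beta(F_\pm)\leq6$ and
\[
\pi I\leq\int_\D\big(|F_+|^2+|F_-|^2\big)\,dA.
\]
The claim now follows from \eqref{HL}.\medskip

\noindent{\em Step 2: The case $D\geq1$.}
Let $\Gamma_\ell:=\{z:\dist(z,\Gamma)<\ell\}$. This set has area at most $C(\ell+\ell^2)$. By \eqref{dist},
\[
\varrho|S|^2\leq C|S|^{3/2}\leq C\dist(\cdot,\Gamma)^{-3}.
\]
Fix $\ell\in(0,1]$. Summing over the sets $\Gamma_{2^{j+1}\ell}\setminus\Gamma_{2^j\ell}$, $j\geq0$, we see that $\C\setminus\Gamma_\ell$ contributes at most $C\ell^{-2}$ to $J$. On $\Gamma_\ell$ we use \eqref{CR} and Minkowski's inequality, and obtain
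\[
\int_{\Gamma_\ell}|S|^{3/2}\,dA\leq\|G\|_{L_1(\Gamma)}^{3/2}\sup_{w\in\C}\int_{\Gamma_\ell}\frac{dA(z)}{|z-w|^{3/2}}\leq CD^{3/4}|\Gamma_\ell|^{1/4}\leq CD^{3/4}\ell^{1/4}.
\]
The choice $\ell=(1+D)^{-1/3}$ leads to $J\leq C(1+D)^{2/3}$. By Step 1,
\begin{equation}\label{GI1}
I\leq C(1+D)^{1/3}
\end{equation}
for all values of $D$. This proves \eqref{GI} if $D\geq1$.\medskip

\noindent{\em Step 3: The case $D\leq1$.}
Now \eqref{GI1} bounds $I$ by a universal constant, hence $\|S_\pm\|_{L_1(\Gamma)}\leq CD^{1/2}$ by \eqref{ELL}. Since $f'$ and $g'$ have $\kH^1$-norm $1$, the first bound in \eqref{HL} gives $\varrho\circ f\leq1$ and $\varrho(g(\zeta))\leq|\zeta|^2$. Therefore
\[
J\leq\int_\D|(S\circ f)f'|^2\,dA+\int_\D\big|\zeta^{-3}((S\circ g)g')(1/\zeta)\big|^2\,dA.
\]
The two functions under the modulus are holomorphic in $\D$, with $\kH^1$-norms $\|S_\pm\|_{L_1(\Gamma)}$. Thus $J\leq CD$ by \eqref{HL}, and Step 1 yields $I\leq CD$. As $I$ is bounded, \eqref{GI} follows.
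\end{proof}

For solutions we obtain estimates that involve only the length.

\begin{lemma}\label{L:AP}
Along a smooth solution to \eqref{P:1} on $(0,T)$ the length is nonincreasing, and
\begin{equation}\label{diss}
\frac d{dt}I(\Gamma(t))=-\frac2\pi\int_{\Gamma(t)}V^2\,ds.
\end{equation}
If $L(\Gamma(t))\leq L_0$ on $(0,T)$, then \eqref{decay} holds on $(0,T)$ and, with a universal constant $C$,
\begin{equation}\label{area}
|\Omega_+(t')\,\triangle\,\Omega_+(t)|\leq CL_0^{5/4}t^{1/4}\qquad\text{for $0<t'<t<T$.}
\end{equation}
\end{lemma}
\begin{proof}
The derivative of the length is $-\int\kappa V\,ds$, which is nonpositive by \eqref{LA}. The identity \eqref{diss} is \eqref{var}. As long as $I=I(\Gamma(t))$ is positive, \eqref{GI} gives
\[
\frac d{dt}\log(1+I^{-2})=-\frac2{I+I^3}\frac{dI}{dt}\geq\frac c{L_0^3},
\]
and \eqref{decay} follows by integration. In particular $I(\Gamma(t))\leq CL_0^{3/2}t^{-1/2}$.

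Each point of the symmetric difference in \eqref{area} lies on the curve at some time in $[t',t]$. With $t_j:=2^{-j}t$, the area formula and \eqref{diss} bound the measure of this set by
\[
\sum_{j\geq1}\int_{t_j}^{2t_j}\int_{\Gamma}|V|\,ds\,dt\leq C\sum_{j\geq1}\big(L_0t_jI(\Gamma(t_j))\big)^{1/2}\leq CL_0^{5/4}t^{1/4}.\qedhere
\]
\end{proof}

\section{The velocity as a singular integral operator}\label{Sec:3}

By \eqref{PK} and \eqref{CR}, the function $G$ solves a singular integral equation with right side $\p_s\kappa$. We show here that this equation has a solution operator which depends smoothly on the tangent angle in $H^{1/2}$, see Lemma~\ref{L:M}.

Given $u\in H^{1/2}$, we always write $\theta(x):=x+u(x)$, and we set
\[
z_u:=\p^{-1}e^{i\theta},\qquad m(u):=\inf_{x\in\R,\ 0<|y|\leq\pi}\Big|\int_0^1e^{i\theta(x+\xi y)}\,d\xi\Big|.
\]
If $\kI$ is an interval of length at most $\pi$ and $\varphi_\kI$ is the mean of $\varphi$ over $\kI$, then
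\begin{equation}\label{VMO}
\frac1{|\kI|}\int_\kI|\varphi-\varphi_\kI|\,dx\leq\Big(\int_\kI\int_\kI\frac{|\varphi(x)-\varphi(x')|^2}{|x-x'|^2}\,dx\,dx'\Big)^{1/2}\leq C\|\varphi\|_{H^{1/2}}.
\end{equation}
The modulus in the definition of $m$ is unchanged when a constant is added to $\theta$. Hence $|m(u+\varphi)-m(u)|\leq C\|\varphi\|_{H^{1/2}}$, and the first of the sets
\[
\kO:=\{u\in H^{1/2}:m(u)>0\},\qquad\kM:=\{u\in\kO:\langle e^{i\theta}\rangle=0\}
\]
is open. For $u\in\kM$, the map $z_u$ parametrizes a Jordan curve $\Gamma_u$ by arclength. This curve is $1/m(u)$-chord-arc. It is also asymptotically smooth, since the double integral in \eqref{VMO} tends uniformly to $0$ with $|\kI|$. If $u\in\kM$ is smooth, then $z_u$ has rotation index $1$ and is therefore positively oriented.

For $u\in\kO$ and $W\in L_2$ we define
\begin{align*}
B(u)[W](x)&:=\frac1\pi\PV\int_{-\pi}^\pi\re\Big(\frac1{a(u)(x,y)}\Big)\frac{W(x+y)}y\,dy,\\[1ex]
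\mu(u)[W]&:=\big(\langle e^{-i\theta}W\rangle,\langle z_ue^{-i\theta}W\rangle\big)\in\C^2=\R^4,
\end{align*}
where
\[
a(u)(x,y):=\int_0^1e^{i\Theta[\theta](x,y,\xi)}\,d\xi,\qquad\Theta[\varphi](x,y,\xi):=\varphi(x+\xi y)+\varphi(x+y)-2\varphi(x).
\]
Note that $|a(u)|\geq m(u)$. To explain these operators, let $u\in\kM$ and
\begin{equation}\label{SW}
F(z):=\frac1{2\pi i}\int_\s\frac{e^{-i\theta(x)}W(x)}{z_u(x)-z}\,dx,\qquad z\notin\Gamma_u.
\end{equation}
In this case $y\,a(u)(x,y)=(z_u(x+y)-z_u(x))e^{i\theta(x+y)-2i\theta(x)}$. By the Plemelj formulas, the limits of $F$ from the left and from the right of the curve satisfy
\begin{equation}\label{Ple}
e^{2i\theta}(F_+-F_-)\circ z_u=W,\qquad\im\big(e^{2i\theta}F_\pm\circ z_u\big)=-\tfrac12B(u)[W].
\end{equation}
Moreover, $\mu(u)[W]=0$ means that $F(z)=O(|z|^{-3})$ at infinity.

At the critical regularity, $B(u)$ differs from $-H$ by a Hilbert--Schmidt operator. For a related property of the Cauchy operator on Weil--Petersson curves see \cite{MW26}.

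\begin{lemma}\label{L:B}
The map $u\mapsto B(u)+H$ is smooth from $\kO$ into the space of Hilbert--Schmidt operators on $L_2$. Moreover, $\mu\in{\rm C}^\infty(\kO,\kL(L_2,\R^4))$.
\end{lemma}
\begin{proof}
The kernel of $\pi(B(u)+H)$ is $y^{-1}\re(1/a(u)-1)$ plus the bounded function $y^{-1}-\frac12\cot(y/2)$. It therefore suffices to show that $u\mapsto1/a(u)-1$ is smooth with values in the complex space
\[
Y:=L_2\big(\s\times(-\pi,\pi),\,y^{-2}dx\,dy\big).
\]
For $q\in[2,\infty)$, the embedding $H^{1/2}\hookrightarrow W^{1/q}_q(\s)$ and the substitution $y\mapsto\xi y$ give
\begin{equation}\label{Th}
\int_\s\int_{-\pi}^\pi\int_0^1|\Theta[\varphi]|^q\,\frac{d\xi\,dy\,dx}{y^2}\leq C_q\|\varphi\|_{H^{1/2}}^q.
\end{equation}
Since
\[
|1/a(u)-1|\leq\frac1{m(u)}\Big(2|y|+\int_0^1|\Theta[u]|\,d\xi\Big),
\]
we have $1/a(u)-1\in Y$.

For fixed $(x,y)$, consider the derivative of $1/a$ at $u$ in the directions $\varphi_1,\ldots,\varphi_n$. It is a linear combination of the terms
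\[
a(u)^{-1-j}\prod_{k=1}^j\int_0^1e^{i\Theta[\theta]}\prod_{l\in\mathcal P_k}\Theta[\varphi_l]\,d\xi,
\]
where $\{\mathcal P_1,\ldots,\mathcal P_j\}$ is a partition of $\{1,\ldots,n\}$. Each term is bounded by
\[
m(u)^{-1-n}\prod_{l=1}^n\Big(\int_0^1|\Theta[\varphi_l]|^{2n}\,d\xi\Big)^{1/(2n)}.
\]
By H\"older's inequality and \eqref{Th} with $q=2n$, its norm in $Y$ does not exceed $C_nm(u)^{-1-n}\prod_l\|\varphi_l\|_{H^{1/2}}$. These bounds hold for all $n$, locally uniformly in $\kO$. Taylor's formula with integral remainder, applied for almost every $(x,y)$, then shows that the pointwise derivatives are Fr\'echet derivatives in $Y$.

The same argument, based on $H^{1/2}\hookrightarrow L_q(\s)$, shows that $u\mapsto e^{\pm i\theta}$ is smooth into $L_2(\s,\C)$. Hence $u\mapsto z_u$ is smooth into $L_\infty(\s,\C)$, and the assertion on $\mu$ follows.
\end{proof}

\begin{lemma}\label{L:INJ}
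Let $u\in\kM$ and $W\in L_2$. If $B(u)[W]=0$ and $\mu(u)[W]=0$, then $W=0$.
\end{lemma}
\begin{proof}
Let $F$ be given by \eqref{SW}, and let $\phi\in\{f,g\}$ be one of the conformal maps of $\Gamma_u$. By (d) and (e), both $(F\circ\phi)(\phi')^{1/2}$ and $(\phi')^{3/2}$ belong to $\kH^2$. Since $F(z)=O(|z|^{-3})$, the function
\[
\zeta^2(\phi')^2\,(F\circ\phi)
\]
belongs to $\kH^1$. It vanishes at $0$ if $\phi=f$ and at $\infty$ if $\phi=g$. Its boundary values are $-|\phi'|^2(\tau^2F)\circ\phi$, which are real by \eqref{Ple}. A function in $\kH^1$ with real boundary values is constant. Hence $F=0$ on both sides of $\Gamma_u$, and \eqref{Ple} gives $W=0$.
\end{proof}

\begin{lemma}\label{L:M}
There are an open set $\kU\subset H^{1/2}$ that contains $\kM$ and a map $M\in{\rm C}^\infty(\kU,\kL(L_2))$ with the following properties.
\begin{itemize}
\item[(i)] The operator $R(u):=M(u)-2H$ is compact for each $u\in\kU$.
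\item[(ii)] The set $\kU$ is invariant under translations in $x$, and $(u,\varphi)\mapsto M(u)[\varphi]$ commutes with them.
\item[(iii)] If $u\in\kM$ is smooth, then $G_{\Gamma_u}\circ z_u=M(u)[u'']$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $Q(u):=B(u)^*B(u)+\mu(u)^*\mu(u)$. By Lemma~\ref{L:B}, the map $Q$ is smooth on $\kO$ and $Q(u)-1$ is compact. For $u\in\kM$ the operator $Q(u)$ is injective by Lemma~\ref{L:INJ}, hence invertible. We define
\[
\kU:=\{u\in\kO:Q(u)\text{ is invertible}\},\qquad M(u):=2Q(u)^{-1}B(u)^*.
\]
Since $B(u)^*-H$ is compact, (i) holds.

Replacing $u$ by $u(\cdot+\eta)$ replaces $\theta$ by $\theta(\cdot+\eta)-\eta$. Neither $a(u)$ nor $|\mu(u)[W]|$ is affected by a constant added to $\theta$, and (ii) follows.

Finally, let $u\in\kM$ be smooth and $W:=G_{\Gamma_u}\circ z_u$. By \eqref{CR}, the function \eqref{SW} is $S$, and $\mu(u)[W]=0$. As $\kappa\circ z_u=1+u'$, the relations \eqref{PK} and \eqref{Ple} give $B(u)[W]=2u''$. Thus $Q(u)[W]=2B(u)^*[u'']$, which is (iii).
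\end{proof}

\section{A quasilinear formulation of the flow}\label{Sec:4}

We now rewrite \eqref{P:1} as an equation for $u$. Any smooth family of Jordan curves has a positively oriented parametrization of the form
\[
z=b+rz_u,\qquad(u,r,b)\in\mathcal X:=\kM\times(0,\infty)\times\C.
\]
Here $2\pi r$ is the length and $b$ is the barycenter of the curve. We call $(u,r,b)$ the state. We introduce a new time $\sigma$ by $dt=r^3d\sigma$, denote $\p_\sigma$ by a dot, and write
\begin{equation}\label{zdot}
\dot z=r(U+iW)e^{i\theta}
\end{equation}
with real $U$ and $W$. Then $W=r^2V$. After a time-dependent shift of $x$ we may assume that $\langle U\rangle=0$. Differentiating \eqref{zdot} in $x$, we find $\dot r/r=U'-\theta'W$ and $\dot u=W'+\theta'U$. By scaling and Lemma~\ref{L:M}~(iii), the law \eqref{P:1} becomes
\begin{equation}\label{AF}
\dot u=W'+\theta'U,\qquad\text{where}\quad W:=M(u)[u''],\quad U:=\p^{-1}(\theta'W),
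\end{equation}
together with
\begin{equation}\label{ODE}
\dot r=-r\langle\theta'W\rangle,\qquad\dot b=r\langle(U+iW)e^{i\theta}\rangle,\qquad\dot t=r^3.
\end{equation}
Conversely, let $u$ be a smooth solution to \eqref{AF} with values in $\kM$, and let $r>0$, $b$, and $t$ solve \eqref{ODE}. Then the two sides of \eqref{zdot} have the same $x$-derivative and the same mean, so we obtain a smooth solution to \eqref{P:1}. In these variables \eqref{diss} and \eqref{GI} read
\begin{equation}\label{diss2}
\frac d{d\sigma}I(\Gamma_u)=-\frac2\pi\|W\|_2^2\leq-cI(\Gamma_u).
\end{equation}

The equation \eqref{AF} is decoupled from \eqref{ODE}. We write it as
\[
\dot u+2\Lambda^3u=\Phi(u),\qquad\Phi(u):=(R(u)[u''])'+\theta'\,\p^{-1}\big(\theta'M(u)[u'']\big),
\]
and study it in the spaces
\begin{align*}
\bE_T&:={\rm C}([0,T],H^{1/2})\cap L_2((0,T),H^2),\\
\bF_T&:=L_2((0,T),H^{-1})+L_{6/5}((0,T),L_2).
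\end{align*}
Interpolation gives
\begin{equation}\label{L6}
\|v\|_{L_6(H^1)}\leq C\|v\|_{L_\infty(H^{1/2})}^{2/3}\|v\|_{L_2(H^2)}^{1/3}.
\end{equation}
Since $\p^{-1}$ maps $L_1(\s)$ into $L_\infty(\s)$, we also have
\begin{equation}\label{tri}
\|v_1\p^{-1}(v_2v_3)\|_{L_{6/5}(L_2)}\leq C\|v_1\|_{L_6(L_2)}\|v_2\|_{L_6(L_2)}\|v_3\|_{L_2(L_2)}.
\end{equation}
In view of Lemma~\ref{L:M}, the map $\Phi$ is therefore smooth from the open set $\{u\in\bE_T:u([0,T])\subset\kU\}$ into $\bF_T$. By a solution to \eqref{AF} on $[0,T]$ we mean an element of this set that satisfies the equation in the sense of distributions.

Given $v_0\in H^{1/2}$ and $F\in\bF_T$, the linear problem $\dot v+2\Lambda^3v=F$, $v(0)=v_0$, has a unique solution. It belongs to $\bE_T$, and
\begin{equation}\label{MR}
\|v\|_{\bE_T}\leq C_0\big(\|v_0\|_{H^{1/2}}+\|F\|_{\bF_T}\big),
\end{equation}
with $C_0$ independent of $T\in(0,1]$. For data with finitely many Fourier modes this follows by testing with $(1+\Lambda)v$ and using \eqref{L6}. The general case follows by density.

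\begin{thm}\label{T:L}
Each $u_*\in\kU$ has an open neighborhood $\kN\subset\kU$ such that, for some $T>0$ and all $u_0\in\kN$, the equation \eqref{AF} has a solution $u(\cdot\,;u_0)$ on $[0,T]$ with initial value $u_0$. Solutions are uniquely determined by their initial values. Moreover:
\begin{itemize}
\item[(i)] The map $u_0\mapsto u(\cdot\,;u_0)$ is smooth from $\kN$ into $\bE_T$.
\item[(ii)] The map $(\sigma,u_0)\mapsto u(\sigma;u_0)$ is smooth from $(0,T)\times\kN$ into $H^k$ for each $k\in\N$. If $u_0$ is smooth, then $u(\cdot\,;u_0)\in{\rm C}([0,T],H^k)$ for each $k\in\N$.
\item[(iii)] If $u_0\in\kM$, then $u(\sigma;u_0)\in\kM$ for all $\sigma\in[0,T]$.
\end{itemize}
\end{thm}
\begin{proof}
{\em Step 1: Existence and uniqueness.}
The constants $C$ may depend on $u_*$, but not on the numbers $\delta,\e,T\in(0,1)$ chosen below. We take $\delta$ so small that the closed $2\delta$-ball about $u_*$ lies in a fixed ball in $\kU$ on which $M$ is bounded and Lipschitz continuous. Let $\ov u(\sigma):=e^{-2\sigma\Lambda^3}u_*$, and let $\Sigma$ be the closed ball in $\bE_T$ with center $\ov u$ and radius $\delta$. If $T$ is small, depending on $\delta$, all $u\in\Sigma$ satisfy
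\[
\|u-u_*\|_{L_\infty(H^{1/2})}\leq2\delta,\qquad\|u\|_{L_2(H^2)}\leq2\delta,\qquad\|\theta'\|_{L_6(L_2)}\leq C(T^{1/6}+\delta^{1/3}).
\]
Since $R(u_*)$ is compact, a splitting into high and low frequencies gives
\[
\|R(u_*)[\varphi'']\|_2\leq\e\|\varphi\|_{H^2}+C_\e\|\varphi\|_{H^{1/2}},\qquad\varphi\in H^2.
\]
For $u,v\in\Sigma$ we write
\[
R(u)[u'']-R(v)[v'']=R(u_*)[(u-v)'']+(R(u)-R(u_*))[(u-v)'']+(R(u)-R(v))[v''].
\]
Estimating the second term of $\Phi$ by \eqref{L6} and \eqref{tri}, we arrive at
\[
\|\Phi(u)-\Phi(v)\|_{\bF_T}\leq C\big(\e+C_\e T^{1/2}+\delta+(T^{1/6}+\delta^{1/3})^2\big)\|u-v\|_{\bE_T}.
\]
We first fix $\e$ and $\delta$ small. For all sufficiently small $T$ the Lipschitz constant above is then at most $1/(4C_0)$, and $\|\Phi(\ov u)\|_{\bF_T}\leq\delta/(8C_0)$.

Consider the problem with parameters
\begin{equation}\label{PP}
\dot v+2\Lambda^3v=\lambda\Phi(v)+2(1-\lambda)\Lambda^3v+\eta v',\qquad v(0)=u_0.
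\end{equation}
Inverting the left side by means of \eqref{MR} turns it into a fixed point equation on $\Sigma$. For $(u_0,\lambda,\eta)$ near $(u_*,1,0)$, the corresponding map has Lipschitz constant at most $1/2$ and moves $\ov u$ by at most $\delta/4$. Hence it has a unique fixed point $v(u_0,\lambda,\eta)$ in $\Sigma$, which lies in the interior. By the implicit function theorem, $v$ is a smooth function of $(u_0,\lambda,\eta)$. The choice $(\lambda,\eta)=(1,0)$ proves existence and (i).

Any two solutions with initial value $u_*$ belong to $\Sigma$ once $T$ is small enough, so they agree for a short time. As $u_*\in\kU$ is arbitrary, uniqueness follows.\medskip

\noindent{\em Step 2: Regularity.}
We use Angenent's parameter trick \cite{An90}. By Lemma~\ref{L:M}~(ii), the function $(\sigma,x)\mapsto v(\sigma/\lambda,x-\eta\sigma/\lambda)$ solves \eqref{AF} whenever $v$ solves \eqref{PP}. For fixed $\sigma\in(0,T)$ and $(\lambda,\eta)$ near $(1,0)$, uniqueness thus gives
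\[
v(u_0,\lambda,\eta)(\sigma)=u(\lambda\sigma;u_0)(\cdot+\eta\sigma).
\]
The left side is smooth in $(u_0,\lambda,\eta)$ with values in $H^{1/2}$. Differentiating $k$ times in $\eta$ at $\eta=0$ shows that $\sigma^k\p_x^ku(\lambda\sigma;u_0)\in H^{1/2}$ is smooth in $(u_0,\lambda)$. This proves the first part of (ii).

If $u_0$ is smooth, then $\eta\mapsto u_0(\cdot+\eta)$ is smooth in $H^{1/2}$. By (i) and translation invariance, all $x$-derivatives of $u(\cdot\,;u_0)$ belong to $\bE_T$.\medskip

\noindent{\em Step 3: Invariance of $\kM$.}
For $\sigma\in(0,T)$ the equation \eqref{AF} yields
\[
\p_\sigma e^{i\theta}=\big((U+iW)e^{i\theta}\big)'+\langle\theta'W\rangle e^{i\theta}.
\]
Hence the function $\langle e^{i\theta}\rangle$, which is continuous on $[0,T]$, solves a homogeneous linear differential equation with the coefficient $\langle\theta'W\rangle\in L_1(0,T)$. It vanishes identically if it vanishes at $\sigma=0$.
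\end{proof}

The next lemma shows that an energy bound controls the norms of the local theory. Forward in time it gives global existence. Backward in time it is the key to uniqueness.

\begin{lemma}\label{L:K}
Let $u$ be a smooth solution to \eqref{AF} on $(\sigma_-,\sigma_+)$ with values in $\kM$, and assume that $I(\Gamma_u)\leq E$. Set $N:=\int_\s u\Lambda u\,dx$. Then
\begin{equation}\label{K1}
\int_{\sigma_-}^{\sigma_+}\|W\|_2^2\,d\sigma\leq\frac{\pi E}2,\qquad\|u''\|_2\leq C(E)\|W\|_2,\qquad|\dot N|\leq C(E)(1+N)\|W\|_2^2,
\end{equation}
and $N$ is bounded. If the interval is bounded, then $u$ extends to a solution on $[\sigma_-,\sigma_+]$ with values in $\kM$, and the state $(u,r,b)$ extends continuously in $\mathcal X$.
\end{lemma}
\begin{proof}
The first two bounds follow from \eqref{diss2} and \eqref{ELL}. We have $\|u'\|_2\leq\|u''\|_2$, and H\"older's inequality for the Fourier coefficients gives
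\begin{equation}\label{K2}
\|u'\|_2^3\leq N\|u''\|_2.
\end{equation}
Since $\|U\|_\infty\leq C\|\theta'\|_2\|W\|_2$, we obtain
\begin{align*}
\tfrac12|\dot N|=\Big|\int_\s(W'+\theta'U)\Lambda u\,dx\Big|&\leq\|u''\|_2\|W\|_2+C\|u'\|_2(1+\|u'\|_2^2)\|W\|_2\\
&\leq C(1+N)\|u''\|_2\|W\|_2.
\end{align*}
This proves \eqref{K1}. The derivative of $\log(1+N)$ is thus integrable, and $N$ is bounded.

Let the interval be bounded. By \eqref{K1} and \eqref{K2}, we have $W,u''\in L_2(L_2)$ and $\theta'\in L_6(L_2)$. Then \eqref{AF} and \eqref{tri} show that both functions $\pm\dot u+2\Lambda^3u$ belong to $L_2(H^{-1})+L_{6/5}(L_2)$. We apply the linear result \eqref{MR} forward in time near $\sigma_+$ and backward in time near $\sigma_-$. It shows that
\[
u\in{\rm C}([\sigma_-,\sigma_+],H^{1/2})\cap L_2((\sigma_-,\sigma_+),H^2).
\]
By \eqref{CA} we have $m(u)\geq1/K(E)$, so the values at the endpoints lie in $\kM$. Finally, $\dot r/r$ and $\dot b/r$ are integrable by \eqref{ODE}.
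\end{proof}

\begin{thm}\label{T:G}
For each initial state in $\mathcal X$ the solution to \eqref{AF}--\eqref{ODE} with $t(0)=0$ exists for all $\sigma\geq0$, and $t(\sigma)\to\infty$ as $\sigma\to\infty$. It defines a smooth solution to \eqref{P:1} on $(0,\infty)$ with the property stated in Theorem~\ref{MT}~{\rm(ii)}. The map that assigns to $t$ and the initial state the state at time $t$ is a continuous semiflow on $\mathcal X$.
\end{thm}
\begin{proof}
Theorem~\ref{T:L} provides a maximal solution $u$ on $[0,\sigma_+)$ with values in $\kM$. It is smooth near each $\sigma_0>0$, as one sees by choosing $u_*=u(\sigma_0)$ and starting slightly before $\sigma_0$. By \eqref{diss2}, the energy is bounded on $(\sigma_0,\sigma_+)$. If $\sigma_+$ were finite, Lemma~\ref{L:K} and Theorem~\ref{T:L} would continue $u$ beyond $\sigma_+$. Hence $\sigma_+=\infty$.

From now on the constants $C,c>0$ may depend on the solution. By \eqref{diss2} and \eqref{K1},
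\begin{equation}\label{tail}
\int_\sigma^\infty\big(\|W\|_2^2+\|u''\|_2^2\big)\,d\sigma'\leq Ce^{-c\sigma},\qquad\sigma\geq1.
\end{equation}
As $N\leq\|u''\|_2^2$ and $N$ is bounded, it follows that
\[
N(\sigma)\leq\int_\sigma^{\sigma+1}(N+|\dot N|)\,d\sigma'\leq Ce^{-c\sigma}.
\]
Moreover, \eqref{AF}, \eqref{ODE}, and \eqref{K2} give
\[
|\langle\dot u\rangle|+|\dot r/r|+|\dot b/r|\leq C(1+\|u'\|_2^2)\|W\|_2\leq C(1+\|u''\|_2)\|W\|_2.
\]
By \eqref{tail}, the integral of the right side over $(\sigma,\sigma+1)$ decays exponentially. Therefore $r\to r_\infty\in(0,\infty)$, $b\to b_\infty$, and $u\to u_\infty$ in $H^{1/2}$, all at an exponential rate, and $u_\infty$ is a constant. In particular $t(\sigma)$ is comparable to $\sigma$.

The constant $u_\infty$ is a stationary solution, and $\Gamma_{u_\infty}$ is a circle. We apply Theorem~\ref{T:L}~(ii) with $u_*=u_\infty$. For large $\sigma$ it yields
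\[
\|u(\sigma+T/2)-u_\infty\|_{H^k}\leq C_k\|u(\sigma)-u_\infty\|_{H^{1/2}}.
\]
Thus $z=b+rz_u$ converges exponentially in each ${\rm C}^k(\s)$.

Covering a compact piece of the orbit by neighborhoods from Theorem~\ref{T:L}, we see that $u$ depends continuously on $u(0)$ in $\bE_T$ for every $T>0$. By \eqref{ODE}, the functions $r$, $b$, and $t$ depend continuously on the initial state, locally uniformly in $\sigma$. The same is then true of the inverse of the increasing bijection $\sigma\mapsto t(\sigma)$. The semiflow property is a consequence of uniqueness.
\end{proof}

It remains to pass from states in $\mathcal X$ to arbitrary rectifiable curves. Here we rely on Lemma~\ref{L:AP}.

\begin{proof}[Proof of Theorem~\ref{MT}]
{\em Step 1: Construction of the solution.}
Let $f$ map $\D$ conformally onto the domain $\Omega_0$ enclosed by $\Gamma_0$, and let $\Gamma^n:=f((1-1/n)\T)$, $n\geq2$. Theorem~\ref{T:G} provides solutions $\Gamma^n(t)$, with states $(u^n,r^n,b^n)(t)$, that start from these smooth curves. By Theorem~\ref{T:L}~(ii), the initial curves are attained in the ${\rm C}^\infty$-topology. Hence (a), (c), and Lemma~\ref{L:AP} give \eqref{decay} for $\Gamma^n(t)$, as well as
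\begin{equation}\label{app}
L(\Gamma^n(t))\leq L_0,\quad I(\Gamma^n(t))\leq I(\Gamma_0),\quad|\Omega^n_+(t)\,\triangle\,\Omega_0|\leq CL_0^{5/4}t^{1/4}+\e_n,
\end{equation}
where $\e_n:=|\Omega_0\setminus f((1-1/n)\D)|\to0$.

Fix $t_0>0$ with $CL_0^{5/4}t_0^{1/4}\leq|\Omega_0|/2$. By \eqref{decay}, the energies are bounded on $[t_0/2,t_0]$, uniformly in $n$. By \eqref{diss}, there are times $t_n\in[t_0/2,t_0]$ at which
\[
\|W^n\|_2^2=(r^n)^3\int_{\Gamma^n(t_n)}V^2\,ds
\]
is bounded uniformly in $n$. After adding multiples of $2\pi$, the functions $u^n(t_n)$ are therefore bounded in $H^2$ by \eqref{ELL}. The numbers $m(u^n(t_n))$ are bounded away from $0$ by \eqref{CA}.

For large $n$ we have $|\Omega^n_+(t_n)\cap\Omega_0|\geq|\Omega_0|/4$. Together with the length bound and the isoperimetric inequality, this shows that $\log r^n(t_n)$ and $b^n(t_n)$ are bounded. Along a subsequence, the times $t_n$ converge, and the states at these times converge in $\mathcal X$. By Theorem~\ref{T:G}, the states $(u^n,r^n,b^n)(t)$ then converge for all $t\geq t_0$ to an orbit of the semiflow.

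Letting $t_0\to0$ and passing to a diagonal sequence, we obtain a smooth solution $\Gamma(t)$ to \eqref{P:1} on $(0,\infty)$ that satisfies (ii). For each $t>0$ the parametrizations of $\Gamma^n(t)$ converge uniformly. By considering winding numbers, we see that $|\Omega^n_+(t)\,\triangle\,\Omega_+(t)|\to0$. Thus
\begin{equation}\label{lim}
L(\Gamma(t))\leq L_0,\qquad|\Omega_+(t)\,\triangle\,\Omega_0|\leq CL_0^{5/4}t^{1/4}.
\end{equation}
Lemma~\ref{L:AP} now yields \eqref{decay} and the monotonicity of the length.\medskip

\noindent{\em Step 2: The initial condition.}
Let $t_j\to0$. By \eqref{lim}, the maps $z(t_j,\cdot)$ are uniformly bounded and uniformly Lipschitz continuous. Along a subsequence they converge uniformly, and $L(\Gamma(t_j))\to L_*\leq L_0$. The image $\Gamma_*$ of the limit is a continuum whose one-dimensional Hausdorff measure is at most $L_*$.

We claim that $\Gamma_0\subset\Gamma_*$. Otherwise some disc centered on $\Gamma_0$ is disjoint from $\Gamma(t_j)$ for all large $j$, and hence lies on one side of $\Gamma(t_j)$. This contradicts \eqref{lim}, because the disc meets both sides of $\Gamma_0$ in sets of positive area.

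A continuum that strictly contains $\Gamma_0$ has measure larger than $L_0$, since $\dist(\cdot,\Gamma_0)$ maps its part outside $\Gamma_0$ onto a nondegenerate interval. Hence $\Gamma_*=\Gamma_0$ and $L_*=L_0$. This proves \eqref{P:2} and completes the proof of (i).\medskip

\noindent{\em Step 3: The energy identity.}
In the limits $\Gamma^n(t)\to\Gamma(t)$ and $\Gamma(t)\to\Gamma_0$, the curves converge in the Hausdorff distance and the enclosed domains converge in measure. Both complementary domains therefore converge in the sense of Carath\'eodory, and the normalized conformal maps converge locally uniformly. Fatou's lemma, applied to \eqref{IL}, and \eqref{app} give
\[
I(\Gamma(t))\leq I(\Gamma_0)\leq\liminf_{t'\to0}I(\Gamma(t')).
\]
Now (iii) follows from \eqref{diss}.\medskip

\noindent{\em Step 4: Uniqueness and continuous dependence.}
Consider any smooth solution to \eqref{P} on $(0,T)$ with bounded energy. By \eqref{CA}, its length is comparable to its diameter. By \eqref{P:2}, the function $\log r$ is thus bounded near $t=0$. Hence $t=0$ corresponds to a finite value of $\sigma$, which we take to be $0$.

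Lemma~\ref{L:K} shows that the solution extends to $\sigma=0$ as a solution to \eqref{AF}--\eqref{ODE}, with an initial state $(u_0,r_0,b_0)\in\mathcal X$. It is therefore an orbit of the semiflow of Theorem~\ref{T:G}. By \eqref{P:2}, the map $b_0+r_0z_{u_0}$ is a constant speed parametrization of $\Gamma_0$. It is positively oriented, being an injective uniform limit of positively oriented embeddings.

Such a parametrization is unique up to a shift of $x$. It determines $r_0$, $b_0$, and $e^{iu_0}$. It also determines $u_0$ up to a multiple of $2\pi$, because integer-valued functions in $H^{1/2}$ are constant. After a constant shift of the parameter and the addition of such a multiple, any two solutions of bounded energy thus have the same initial state, and they coincide. If $I(\Gamma_0)<\infty$, the solution from Step~1 has bounded energy by (iii). The continuous dependence is the last assertion of Theorem~\ref{T:G}, and (iv) is proved.
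\end{proof}

\appendix
\section{Variation formulas for the length and the energy}\label{Sec:A}

\begin{proof}[Proof of \eqref{PK}]
Let $\gamma$ be the arclength parametrization of $\Gamma$. Since $\gamma''/\gamma'=i\kappa$, we have $\kS\gamma=i\p_s\kappa+\kappa^2/2$. For $\phi\in\{f,g\}$ we write $\phi^{-1}\circ\gamma=e^{i\alpha}$ with real $\alpha$. The chain rule gives
\[
\tau^2S_\pm+i\p_s\kappa+\kappa^2/2=\kS(e^{i\alpha})=\kS\alpha+(\alpha')^2/2,
\]
and the right side is real.
\end{proof}

\begin{proof}[Proof of \eqref{LA}]
Let $h:=f^{-1}$ in $\Omega_+$ and $h:=1/g^{-1}$ in $\Omega_-$. Locally, $2\varrho=|\chi_1|^2-|\chi_2|^2$, where $\chi_1:=(h')^{-1/2}$ and $\chi_2:=h\chi_1$ both solve $\chi''+S\chi/2=0$. This gives the first of the identities
\begin{equation}\label{rho}
\p_{\ov z}^2\varrho=-\tfrac12\ov S\varrho,\qquad|\nabla\varrho|^2-\varrho\Delta\varrho=1.
\end{equation}
The second is Liouville's equation for the hyperbolic metric.

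The function $\varrho$ is smooth up to $\Gamma$ from either side and vanishes there. Let $\nu:=\pm i\tau$ be the normal that points into $\Omega_\pm$. On $\Gamma$ we have $2\p_{\ov z}\varrho=\nu$ and $\Delta\varrho=\p_\nu^2\varrho\mp\kappa$. The normal derivative of the second identity in \eqref{rho} gives $2\p_\nu^2\varrho=\Delta\varrho$. Hence $\Delta\varrho=\mp2\kappa$ on $\Gamma$.

At infinity, $\nabla^j\varrho=O(|z|^{2-j})$ and $S=O(|z|^{-4})$, so no terms at infinity arise below. If $X$ is smooth on $\ov{\Omega_\pm}$, has bounded gradient, and equals $i\tau\omega$ on $\Gamma$, then Stokes' theorem gives
\begin{equation}\label{Stokes}
\int_\Gamma\omega\,\tau^2S_\pm\,ds=\pm2\int_{\Omega_\pm}S\,\p_{\ov z}X\,dA.
\end{equation}
For $X=2\p_{\ov z}\varrho$ we have $\omega=\pm1$ and $\p_{\ov z}X=-\ov S\varrho$. This proves the first formula in \eqref{LA}.

For $X=-\Delta\varrho\,\p_{\ov z}\varrho$ we have $\omega=\kappa$ on both sides. By \eqref{rho}, $\p_{\ov z}\Delta\varrho=-2\ov S\p_z\varrho$, and therefore
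\[
\p_{\ov z}X=\tfrac12\ov S\big(\varrho\Delta\varrho+|\nabla\varrho|^2\big)=\tfrac14\ov S\Delta(\varrho^2).
\]
As $\varrho^2$ and its gradient vanish on $\Gamma$, \eqref{Stokes} and Green's formula lead to
\[
\int_\Gamma\kappa G\,ds=\frac12\int_{\C\setminus\Gamma}|S|^2\Delta(\varrho^2)\,dA=\frac12\int_{\C\setminus\Gamma}\varrho^2\Delta|S|^2\,dA=2\int_{\C\setminus\Gamma}\varrho^2|S'|^2\,dA.\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{var}]
Near a given time we keep $f(0)$ fixed and require that $f'(0)$ and $g'(\infty)$ be positive. Write $\pi I=E_++E_-$, where $E_+$ collects the terms of \eqref{IL} that contain $f$ and $E_-$ those that contain $g$. For $\phi\in\{f,g\}$ set
\[
Y:=\frac{\p_t\phi}{\zeta\phi'},\qquad Z:=1+\frac{\zeta\phi''}{\phi'}.
\]
These functions are holomorphic in $\D$, respectively in $\D^*\cup\{\infty\}$, and $Z$ equals $1$ at $0$, respectively at $\infty$. We have $\p_t\log|\phi'|=\re(\zeta Y'+ZY)$. Green's formula and the mean value property give
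\[
\frac{dE_\pm}{dt}=\pm2\int_\T\re(\zeta Y'+ZY)\re Z\,|d\zeta|.
\]
By Green's formula, $\re(\zeta Y')\re Z$ and $\re Y\re(\zeta Z')$ have the same integral over $\T$. Next,
\[
\re(ZY)\re Z=\re Y(\re Z)^2-\tfrac12\im Y\im(Z^2).
\]
Since $Y(Z^2-1)$ has mean zero on $\T$, the functions $\im Y\im(Z^2)$ and $\re Y\re(Z^2-1)$ also have the same integral. Using $\zeta^2\kS\phi=\zeta Z'-(Z^2-1)/2$, we obtain
\[
\frac{dE_\pm}{dt}=\pm2\int_\T\re Y\big(\re(\zeta^2\kS\phi)+(\re Z)^2\big)\,|d\zeta|.
\]
On $\T$ we have $|\phi'|\re Y=-V\circ\phi$ and $\re Z=|\phi'|\,\kappa\circ\phi$. With \eqref{pull} we conclude that
\[
\frac{dE_\pm}{dt}=\mp2\int_\Gamma V(P_\pm+\kappa^2)\,ds.
\]
The sum of these two identities is \eqref{var}.
\end{proof}

\section{An estimate for the chord-arc constant}\label{Sec:B}

\begin{proof}[Proof of \eqref{CA}]
The constants below depend only on $E$. By (b), the curve $\Gamma$ satisfies Ahlfors' condition: any two points $p,q\in\Gamma$ are joined by a subarc of diameter at most $C|p-q|$. It therefore suffices to show that every subarc $\gamma$ satisfies
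\begin{equation}\label{LD}
L(\gamma)\leq C\diam\gamma.
\end{equation}

Assume first that $\diam\gamma\leq\frac14\diam\Gamma$. Then there is $p\in\Gamma$ with $\dist(p,\gamma)\geq\diam\gamma$. The inversion $\iota(z):=1/(z-p)$ changes the ratio of the length and the diameter of $\gamma$ by a factor of at most $4$. Let $\phi$ map the upper half-plane conformally onto $\iota(\Omega_+)$, with $\phi(\infty)=\infty$ and $\phi([-1,1])=\iota(\gamma)$. By (b), the Dirichlet integral of $\log|\phi'|$ is at most $\pi E$. The Lebedev--Milin inequality states that
\[
\log\Big(\frac1{2\pi}\int_\T e^v\,|d\zeta|\Big)\leq v(0)+\frac1{4\pi}\int_\D|\nabla v|^2\,dA
\]
for real harmonic $v$ with finite Dirichlet integral, see e.g. \cite{OPS88}. Transferred to the half-plane, it gives
\[
L(\iota(\gamma))\leq2\int_\R\frac{|\phi'(x)|}{1+x^2}\,dx\leq2\pi e^{E/4}|\phi'(i)|.
\]
The arc $\iota(\gamma)$ has harmonic measure $1/2$ at $\phi(i)$. By Koebe's theorem and Beurling's projection estimate,
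\[
|\phi'(i)|\leq2\dist(\phi(i),\iota(\Gamma))\leq C\diam\iota(\gamma).
\]
This proves \eqref{LD} in the present case.

For the remaining arcs it is enough to show that $L(\Gamma)\leq C\diam\Gamma$. We cut $\Gamma$ into consecutive arcs $\gamma_1,\ldots,\gamma_n$ of diameter $\frac14\diam\Gamma$ and possibly one more arc of smaller diameter. By Ahlfors' condition, the initial points of $\gamma_1,\ldots,\gamma_n$ have mutual distances at least $C^{-1}\diam\Gamma$. Hence $n\leq C$, and the claim follows by applying the first case to each piece.
\end{proof}

\end{document}
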